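# Convergence of upwind finite elements for compressible Navier–Stokes flow for all γ > d/2, with arbitrary anisotropic viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two implicit upwind schemes for the isentropic compressible Navier–Stokes equations on unstructured meshes. One is the classical Crouzeix–Raviart scheme. The other is a time-dependent version of the gradient-robust $H(\mathrm{div})$-HDG scheme of Lederer and Merdon. We prove that both converge, along subsequences, to renormalized weak solutions for all finite-energy data and every adiabatic exponent $\gamma>d/2$. No artificial pressure, artificial density diffusion or bound on the numerical solution is needed. In three dimensions such convergence was known only for $\gamma>3$. The proof allows any constant coercive viscosity tensor. It therefore also gives global weak solutions of the anisotropic compressible Navier–Stokes equations, with no smallness condition on the anisotropy.

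## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be bounded and open, and let $Q=(0,T)\times\Omega$. We consider

$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\mathcal Lu+\rho g+f,\qquad u|_{\partial\Omega}=0. \tag{1.1}$$

Here $p(\rho)=a\rho^\gamma$ with $a>0$, $f\in L^2(\Omega)$, $g\in L^\infty(\Omega)$, and $\mathcal Lu=\operatorname{div}(\mathbb A\nabla u)$. The viscosity tensor $\mathbb A$ is a constant symmetric linear map on $\mathbb R^{d\times d}$ with

$$\mathbb A\xi:\xi\ge a_0|\xi+\xi^{T}|^2,\qquad a_0>0. \tag{1.2}$$

A Newtonian fluid corresponds to $\mathbb A\xi=\mu\xi+(\mu+\lambda)(\operatorname{tr}\xi)\,\mathrm{Id}$, with $\mu>0$ and $\mu+\lambda\ge0$.

### Known convergence results

For the steady Stokes problem with a linear pressure law, convergence was proved in [16], and for gradient-robust schemes in [1, 21]. There, weak convergence of the density suffices. Nonlinear pressure laws require strong convergence. For steady problems on unstructured meshes this was obtained with added stabilization [9, 24]. Stabilizing the continuity equation in this way compromises gradient-robustness [21].

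For (1.1), the basic result is due to Karper [19]; see also [11, 20]. He proved convergence to a weak solution for $d=3$ and $\gamma>3$, with artificial density diffusion. He notes that this range has no physical applications, and that the restriction "seems absolutely necessary to prove convergence of the method".

For physical exponents, the known results give convergence to measure-valued solutions [12, 13], or assume that a strong solution exists [17]. The recent convergence theorem [14] for heat-conducting flow assumes uniform pointwise bounds on the numerical solution.

### Known existence results

For Newtonian stress, weak solutions exist for $\gamma>d/2$ by the Lions–Feireisl theory [22, 15]. In three dimensions, recent preprints lower this to $\gamma>4/3$ on the torus [18] and $\gamma>9/8$ on $\mathbb R^3$ [23]. These proofs use isotropy.

For anisotropic stress, Bresch and Jabin [6] obtained periodic weak solutions when the anisotropy is small and $\gamma$ is large (above $3$ if $d=3$). Bresch and Burtea treated the quasi-stationary Stokes system [4] and the stationary system [5]. To my knowledge, existence for (1.1) with large data and large anisotropy was open for every $\gamma$.

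### New results

- **Theorem 1** proves convergence to weak solutions for all $\gamma>d/2$, without stabilization. This includes monatomic gases in three dimensions and every $\gamma>1$ in two.
- **Corollary 2** gives weak solutions for every tensor satisfying (1.2) and every $\gamma>d/2$.
- **Proposition 3** shows that the convergent HDG scheme can be both gradient-robust and exactly well-balanced.

The schemes are of lowest order. The isothermal case, and $\gamma\le3/2$ in three dimensions, are not covered.

### Method

There are two obstacles.

First, truncating the discrete density produces numerical dissipation that is only bounded in $L^1$. In Lions' effective flux argument this term multiplies the potential $\Delta^{-1}\operatorname{div}(\rho u)$, which is unbounded. We truncate the potential as well (Section 5), in the spirit of [2, 7].

Second, the effective flux is nonlocal for anisotropic stress. The discrete viscous operator has the same defect at the grid scale, even for a Newtonian fluid. Following Bresch and Burtea [4], we use the sign of the correlation between pressure and dilatation. Their argument needs $p\in L^2$, which is not available here. We show instead that the *variance* of the pressure is integrable, which sharpens Feireisl's oscillation bound [10]. We then obtain the sign by treating resolved scales and grid scales separately (Section 6).

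## 2. The schemes and the results

### Weak solutions

Put $H=p/(\gamma-1)$ and $\mathcal E(\rho,m)=\int\big(|m|^2/(2\rho)+H(\rho)\big)$. The data satisfy $\rho_0\ge0$, $m_0=0$ on $\{\rho_0=0\}$, and $\mathcal E(\rho_0,m_0)<\infty$.

A *weak solution* is a pair $0\le\rho\in L^\infty(0,T;L^\gamma)$, $u\in L^2(0,T;H^1_0)$ with the following properties.

1. The momentum equation holds in $\mathcal D'([0,T)\times\Omega)$ with datum $m_0$.
2. After extension by zero, the equation
$$\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+(\rho b'(\rho)-b(\rho))\operatorname{div}u=0$$
holds in $\mathcal D'([0,T)\times\mathbb R^d)$ with datum $b(\rho_0)$. This is required for $b(\rho)=\rho$ and for all $b\in C^1[0,\infty)$ that are constant for large arguments.
3. For almost every $t$,
$$\mathcal E(\rho,\rho u)(t)+\int_0^t\!\!\int\mathbb A\nabla u:\nabla u\le\mathcal E(\rho_0,m_0)+\int_0^t\!\!\int(\rho g+f)\cdot u .$$

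### Discrete spaces

We use conforming, shape-regular, quasi-uniform simplicial meshes of size $h$. They cover polytopes $\Omega_h\subset\Omega$, and every compact subset of $\Omega$ lies in $\Omega_h$ for small $h$. If $\Omega$ is a polytope, one may take $\Omega_h=\Omega$. Discrete functions are extended by zero. A bar denotes cell averages.

The velocity space $X_h$ is one of the following.

**(CR)** The Crouzeix–Raviart space with zero means on boundary faces. We put $\delta v=0$. In this case we also assume that $\mathbb A$ is positive definite on all matrices, as the Newtonian tensor above is.

**(HDG)** The lowest-order space of [21]. It consists of pairs $(v,\hat v)$, where $v\in H_0(\operatorname{div},\Omega_h)$ is piecewise affine and $\hat v$ is tangential and affine on each face, with $\hat v=0$ on $\partial\Omega_h$. We write $v$ for the pair. On $\partial K$, $\delta v$ denotes the tangential part of $\hat v-v|_K$.

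For a fixed, sufficiently large $\alpha$, let $A_h=\sum_KA_K$, where

$$A_K(u,v)=\int_K\mathbb A\nabla u:\nabla v+\int_{\partial K}\Big((\mathbb A\nabla u)n\cdot\delta v+(\mathbb A\nabla v)n\cdot\delta u+\frac\alpha h\,\delta u\cdot\delta v\Big).$$

### The scheme

For an interior face $F=K\cap L$, let $u_{KL}$ be the mean over $F$ of the normal component of $u$ pointing from $K$ to $L$. Fix $\kappa=\kappa_h\in[0,1]$ and put

$$w_{KL}=\max(-u_{KL},0)+\kappa .$$

For piecewise constant $z$, let $J[z]$ be the lowest-order Raviart–Thomas field with normal component $z_Ku_{KL}+w_{KL}(z_K-z_L)$ from $K$ to $L$, and zero normal component on $\partial\Omega_h$. Then

$$\operatorname{div}J[z]\big|_K=z_K\operatorname{div}_hu+\sum_L\frac{|F|}{|K|}w_{KL}(z_K-z_L). \tag{2.1}$$

The choice $\kappa=0$ is pure upwinding. The choice $\kappa=h^\epsilon$ gives the diffusive upwind flux used in [13].

Let $\tau$ be the time step, with $T/\tau\in\mathbb N$. Discrete functions are constant on each interval $((n-1)\tau,n\tau]$. Write $\check z(t)=z(t-\tau)$ and $\partial_\tau z=(z-\check z)/\tau$.

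At each time level we seek a piecewise constant $\rho_h>0$ and $u_h\in X_h$. With $m_h=\rho_h\bar u_h$ and $p_h=p(\rho_h)$, they must satisfy

$$\partial_\tau\rho_h+\operatorname{div}J[\rho_h]=0, \tag{2.2}$$

$$\int\big(\partial_\tau m_h+\operatorname{div}J[m_h]\big)\cdot v+A_h(u_h,v)-\int p_h\operatorname{div}_hv=\int f\cdot v+\mathcal G_h(\rho_h;v) \tag{2.3}$$

for all $v\in X_h$.

The gravity term is $\mathcal G_h(\rho;v)=\int\rho g\cdot v$. If $g=\nabla\psi$ with $\psi$ Lipschitz, we also allow

$$\mathcal G_h(\rho;v)=\sum_{F=K\cap L}|F|\,\rho_F\,v_{KL}(\bar\psi_L-\bar\psi_K),\qquad \rho_F=\frac{p(\rho_L)-p(\rho_K)}{H'(\rho_L)-H'(\rho_K)}, \tag{2.4}$$

with $\rho_F=\rho_K$ if $\rho_L=\rho_K$. Means of this kind are familiar from well-balanced finite volume methods. Since $p'=\rho H''$, the value $\rho_F$ lies between $\rho_K$ and $\rho_L$.

The initial values $\rho_h^0>0$ and $m_h^0=\rho_h^0\bar u_h^0$ are piecewise constant. We assume that they converge in $L^1$ to $\rho_0$ and $m_0$, and that $\limsup\mathcal E(\rho_h^0,m_h^0)\le\mathcal E(\rho_0,m_0)$. By Jensen's inequality, $\rho_h^0=\bar\rho_0+h$ and $m_h^0=\bar m_0$ qualify.

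For (CR) with $\kappa=0$, this is Karper's scheme without its artificial diffusion, as studied in [17].

### Results

**Theorem 1.** *Let $\gamma>d/2$. For all $h$ and $\tau$, the scheme (2.2)–(2.3) has a solution with positive density and conserved mass.*

*Suppose that $h\to0$, $\tau\to0$ and $h^2/\tau\to0$; for example, $\tau\simeq h$. Then every sequence of discrete solutions has a subsequence such that*

$$\rho_h\to\rho\ \text{ in }L^1(Q)\cap L^\gamma_{\rm loc}(Q),\qquad \sqrt{\rho_h}\,\bar u_h\to\sqrt\rho\,u\ \text{ in }L^2(Q),\qquad u_h\rightharpoonup u\ \text{ in }L^2(Q),$$

*and $(\rho,u)$ is a weak solution of (1.1).*

Applying this to (HDG), on the simplices of a uniform triangulation that lie in $\Omega$, gives the following.

**Corollary 2.** *Let $\Omega$ be any bounded open set, let $\mathbb A$ satisfy (1.2), and let $\gamma>d/2$. Then (1.1) has a weak solution for every $T$ and all finite-energy data.*

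**Proposition 3.** *Let $\kappa=0$. A state with $\rho_h>0$ and $u_h=0$ is an exact steady solution of the scheme in each of the following cases.*

*(a) Gradient-robustness: the space is (HDG), $g=0$, $f=\nabla\varphi$ with $\varphi\in H^1$, and $p(\rho_h)-\bar\varphi$ is constant.*

*(b) Well-balancedness: $f=0$, gravity is given by (2.4), and $H'(\rho_h)-\bar\psi$ is constant.*

*Proof.* All fluxes vanish. In (a), $\int f\cdot v=-\int\bar\varphi\operatorname{div}v=-\int p_h\operatorname{div}v$. In (b),
$$-\int p_h\operatorname{div}_hv=\sum_F|F|v_{KL}\big(p(\rho_L)-p(\rho_K)\big)=\mathcal G_h(\rho_h;v).\qquad\square$$

The rest of the paper proves Theorem 1.

## 3. Stability and consistency

Put $q=2\gamma/(\gamma+1)$. Since $\gamma>d/2$, we can fix $s\in(2,\infty)$ with

$$\frac1q+\frac1s<1,\qquad \vartheta:=1-d\Big(\frac12-\frac1s\Big)>0 .$$

The letter $r$ denotes an exponent greater than $1$, which may be decreased finitely many times. We write $L^2L^s$ for $L^2(0,T;L^s)$, and similarly for other spaces.

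### Finite element facts

Let $|v|_K^2=\|\nabla v\|_{L^2(K)}^2+h^{-1}\|\delta v\|_{L^2(\partial K)}^2$ and $\|v\|_h^2=\sum_K|v|_K^2$.

All degrees of freedom belong to faces. For (CR) they are the face means. For (HDG) they are the components of $v\cdot n$ and $\hat v$ at the vertices of each face. Let $[v]$ be the piecewise constant function whose value on $K$ is the largest modulus of a degree of freedom on $\partial K$.

**(F1)** On $K$, $[v]$ is comparable to $\|v\|_{L^\infty(K)}+\|\delta v\|_{L^\infty(\partial K)}$, and $|v|_K\le Ch^{-1}|K|^{1/2}[v]$.

**(F2)** Vertex averaging gives a continuous piecewise affine field $\mathcal Cv\in H^1_0(\Omega_h)$. We regard it as an element of $X_h$ with $\delta\,\mathcal Cv=0$. It satisfies
$$\|\nabla\mathcal Cv\|_2+h^{-1}\|[v-\mathcal Cv]\|_2+\|v\|_s+h^{-\vartheta}\big(\|v-\mathcal Cv\|_s+h\|\nabla_hv\|_s\big)\le C\|v\|_h .$$

**(F3)** We have $A_K(v,v)\ge0$, $|A_K(u,v)|\le C|u|_K|v|_K$, and $A_h(v,v)\ge c\|v\|_h^2$.

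**(F4)** The interpolant $\Pi:H^1_0(\Omega_h)\to X_h$ defined by face moments is local and reproduces affine fields. It satisfies $\operatorname{div}_h\Pi\phi=\overline{\operatorname{div}\phi}$ and, for $1\le\nu\le\infty$,
$$\|\Pi\phi\|_h\le C\|\nabla\phi\|_2,\qquad \|[\Pi\phi]\|_2\le C(\|\phi\|_2+h\|\nabla\phi\|_2),\qquad \|\Pi\phi-\phi\|_\nu\le Ch\|\nabla\phi\|_\nu .$$

**(F5)** For $\phi\in H^2$ with compact support in $\Omega_h$,
$$\Big|A_h(v,\Pi\phi)+\int\mathcal Cv\cdot\mathcal L\phi\Big|\le Ch\|v\|_h\|\nabla^2\phi\|_2 .$$

These facts are standard, and we recall the reasons. (F1) and (F4) follow by scaling. (F2) follows from the Sobolev and inverse inequalities and the averaging estimate [3]
$$\|\nabla_h(v-\mathcal Cv)\|_2^2+h^{-2}\|v-\mathcal Cv\|_2^2\le Ch^{-1}\sum_F\|\text{jump of }v\|_{L^2(F)}^2 .$$
The jumps have mean zero for (CR), and are controlled by $\delta v$ for (HDG).

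For (F3), the bound $|\mathbb A\xi|^2\le C\,\mathbb A\xi:\xi$ gives, for large $\alpha$,
$$A_K(v,v)\ge\tfrac12\int_K\mathbb A\nabla v:\nabla v+h^{-1}\|\delta v\|^2_{L^2(\partial K)} .$$
For (HDG), coercivity then follows from Korn's inequality for $\mathcal Cv$.

For (F5), interpolation estimates and integration by parts show that, up to the stated error, $A_h(v,\Pi\phi)$ equals
$$-\int v\cdot\mathcal L\phi+\sum_K\int_{\partial K}(\mathbb A\nabla\phi)n\cdot(v+\delta v).$$
For (HDG) the sum vanishes, because $v+\delta v$ is single-valued and zero on the boundary. For (CR) it is the usual $O(h)$ consistency error.

### The forces

Let $\psi_F$ be the mean of $\psi$ on $F$. Then (2.4) can be written as

$$\mathcal G_h(\rho;v)=\sum_K\sum_L|F|\rho_Fv_{KL}(\psi_F-\bar\psi_K),\qquad |\psi_F-\bar\psi_K|\le Ch. \tag{3.1}$$

So for either gravity term, the right side of (2.3) equals $\int f_h\cdot v$ for a function $f_h$ with $\|f_h\|_\nu\le C(1+\|\rho_h\|_\nu)$, $1\le\nu\le2$.

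### Discrete identities

Write
$$e_h=\operatorname{div}_hu_h,\qquad U_h=\mathcal Cu_h,\qquad I_h=\partial_\tau m_h+\operatorname{div}J[m_h].$$

For a function $b$, let $b(x|y)=b(x)-b(y)-b'(y)(x-y)=\int_y^x(x-z)b''(z)\,dz$. Multiplying (2.2) by $b'(\rho_h)$ and using (2.1) gives

$$\partial_\tau b(\rho_h)+\operatorname{div}J[b(\rho_h)]+(\rho b'-b)(\rho_h)\,e_h+\mathcal N_b=0, \tag{3.2}$$

where
$$\mathcal N_b|_K=\frac1\tau b(\check\rho_K|\rho_K)+\sum_L\frac{|F|}{|K|}w_{KL}\,b(\rho_L|\rho_K).$$

The quantity $\mathcal N_b$ is linear and monotone in $b''$. In particular, $|b''|\le CH''$ implies $|\mathcal N_b|\le C\mathcal N_H$.

For piecewise constant $z$, (2.1) and (2.2) also give

$$\big(\partial_\tau(\rho_hz)+\operatorname{div}J[\rho_hz]\big)\big|_K=\check\rho_K\partial_\tau z_K+\sum_L\frac{|F|}{|K|}w_{KL}\rho_L(z_K-z_L). \tag{3.3}$$

Define
$$\mathcal N_{\rm kin}|_K=\frac\tau2\check\rho_K|\partial_\tau\bar u_K|^2+\frac12\sum_L\frac{|F|}{|K|}w_{KL}\rho_L|\bar u_K-\bar u_L|^2 .$$

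Use (3.3) with $z=\bar u_h$ and $z=|\bar u_h|^2/2$, and use (3.2) with $b=H$. This shows that (2.2) alone implies

$$\int I_h\cdot u_h-\int p_he_h=\partial_\tau\mathcal E(\rho_h,m_h)+\int(\mathcal N_H+\mathcal N_{\rm kin}). \tag{3.4}$$

**Lemma 4.** *The scheme has a solution with positive density and conserved mass. Every solution satisfies*
$$\sup_t\mathcal E(\rho_h,m_h)+\int_0^T\|u_h\|_h^2\,dt+\iint(\mathcal N_H+\mathcal N_{\rm kin})\le C .$$

*Proof.* Fix a time level and $u\in X_h$. Equation (2.2), multiplied by $|K|$, is a linear system with nonpositive off-diagonal entries and positive column sums. It has a unique solution $\rho[u]$. This solution is positive, depends continuously on $u$, and has the previous mass.

Insert $\rho[u]$ in (2.3). By (3.4) and (F3), the residual tested with $u$ is at least $c\|u\|_h^2-C_{h,\tau}(1+\|u\|_h)$. Brouwer's theorem gives a zero of the residual.

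For the estimate, take $v=u_h$. The right side is at most $C(1+\|\rho_h\|_{s'})\|u_h\|_h$. Interpolation between $L^1$ and $L^\gamma$ gives $\|\rho_h\|_{s'}^2\le C\mathcal E^\theta$ with $\theta=2/(s(\gamma-1))<1$. Summing in time bounds the left side of the claim by $C(1+\sup_t\mathcal E)^\theta$, and the claim follows. $\square$

Consequently $\rho_h$ is bounded in $L^\infty L^\gamma$, $m_h$ and $f_h$ in $L^\infty L^q$, and $U_h$ in $L^2H^1_0$. Hölder's inequality gives

$$\|J[z]\|_{\nu_1}+\|zU_h\|_{\nu_1}\le C\|z\|_\nu(1+\|u_h\|_h),\qquad 1/\nu_1=1/\nu+1/s\le1. \tag{3.5}$$

**Lemma 5.**

*(a) The differences $\rho_h-\check\rho_h$ and $m_h-\check m_h$ tend to $0$ in measure. So does $J[z_h]-z_hU_h$, for $z_h=m_h$ and for $z_h=b(\rho_h)$ with $b$ Lipschitz.*

*(b) $hI_h\to0$ in $L^r(Q)$.*

*(c) At each time, in $\mathcal D'(\Omega_h)$,*
$$\partial_\tau m_h+\operatorname{div}(m_h\otimes U_h)+\nabla p_h=\operatorname{div}(\Sigma_h+R_h)+f_h. \tag{3.6}$$
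*Here $R_h\to0$ in $L^r(Q)$, $\|\Sigma_h\|_2\le C\|u_h\|_h$, and $\int\Sigma_h:\nabla\phi=A_h(u_h,\Pi\phi)$ for $\phi\in H^1_0(\Omega_h)$.*

*Proof.* (a) Number the neighbours of each cell. Then $\rho_L$, $\bar u_L$ and $w_{KL}$ become finitely many functions of $(t,x)$, all bounded in $L^1(Q)$.

By Lemma 4, $w_{KL}H(\rho_L|\rho_K)$ and $H(\check\rho_h|\rho_h)$ tend to $0$ in $L^1$. The function $H(\cdot|\cdot)$ is continuous on $[0,\infty)^2$ and positive off the diagonal. Hence $w_{KL}|\rho_L-\rho_K|$ and $\rho_h-\check\rho_h$ tend to $0$ in measure.

Lemma 4 also shows that $w_{KL}\rho_L|\bar u_L-\bar u_K|^2$ and $\check\rho_h|\tau\partial_\tau\bar u_h|^2$ tend to $0$ in $L^1$. So $w_{KL}|m_L-m_K|$ and $m_h-\check m_h$ tend to $0$ in measure.

Finally, $|J[z]-zJ[1]|\le C\sum_Lw_{KL}|z_L-z_K|$ on $K$, and $J[1]-U_h=O(h)$ in $L^2(Q)$.

(b) By (3.3),
$$|hI_h|\le C\Big(\frac{h^2}\tau\check\rho_h+h\sum_Lw_{KL}\rho_L\Big)^{1/2}\mathcal N_{\rm kin}^{1/2}.$$
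The bracket tends to $0$ in $L^\nu(Q)$ for some $\nu>1$, and $\mathcal N_{\rm kin}$ is bounded in $L^1$.

(c) The field $\Sigma_h$ exists by (F3), (F4) and the Riesz theorem. Take $v=\Pi\phi$ in (2.3). The pressure term is exactly $\int p_h\operatorname{div}\phi$. Moreover,
$$\Big|\int(I_h-f_h)\cdot(\Pi\phi-\phi)\Big|\le Ch\|I_h-f_h\|_r\|\nabla\phi\|_{r'} .$$
By duality and (b), this error is the divergence of a field that tends to $0$ in $L^r(Q)$. The difference $J[m_h]-m_h\otimes U_h$ tends to $0$ in $L^r(Q)$ by (a), (3.5) and Vitali's theorem. $\square$

## 4. Weak limits

Embed $\overline\Omega$ in a large torus $\mathbb T$. Let $M_\ell$ denote spatial mollification at scale $\ell$. We choose a smooth, even, nonnegative, compactly supported kernel with nonnegative Fourier transform.

Fix a smooth, concave, nondecreasing function $T_1$ on $\mathbb R$, with $T_1(y)=y$ for $y\le1$ and $T_1$ constant for $y\ge2$. Put $T_k(y)=kT_1(y/k)$.

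By a *truncation* we mean $\beta_h=b(\rho_h)$ with $b=T_k$ or $b=T_k\circ p$. These functions $b$ are bounded and Lipschitz, vanish at $0$, and satisfy $|b''|\le C_kH''$. For them, (3.2) holds on all of $\mathbb T$.

**Young measures.** Sequences $X_h,Y_h$ bounded in $L^1$ generate a joint Young measure along a subsequence. We write $\mathbb EX_h$, $\operatorname{Cov}(X_h,Y_h)$ and $\sigma(X_h)$ for the mean, covariance and standard deviation under this measure. These are functions of $(t,x)$ and do not depend on $h$.

If $X_h$ is locally equi-integrable, then $\mathbb EX_h$ is its weak limit. Also, $\sigma(X_h)^2=\frac12\mathbb E|X'-X''|^2$, where $X',X''$ are independent samples of the Young measure.

We fix a subsequence along which $U_h\rightharpoonup u$ in $L^2H^1_0$ and $(\rho_h,e_h)$ generates a Young measure. Later extractions do not change this measure. Put
$$\rho=\mathbb E\rho_h,\qquad P=\mathbb Ep_h,\qquad \beta=\mathbb E\beta_h .$$
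Since $e_h=\operatorname{div}J[1]$, we have $\mathbb Ee_h=\operatorname{div}u$. Moreover $\sigma(e_h)\in L^2(Q)$.

**Compactness in time.** Suppose that $z_h$ is piecewise constant in time, bounded in $L^\infty L^q$, and converges weakly to $z$. Suppose also that $\partial_\tau z_h$ is bounded in $L^1H^{-j}(\mathbb T)$ for some $j$. Then each Fourier coefficient of $z_h$ is bounded in $BV(0,T)$. Therefore

$$M_\ell z_h\to M_\ell z\quad\text{in }L^\nu L^\infty,\qquad\text{for fixed }\ell>0\text{ and all }\nu<\infty. \tag{4.1}$$

By (2.2), (3.2) and (3.6), this applies to $\rho_h$, to truncations, and to $\eta m_h$ for $\eta\in C_c^\infty(\Omega)$.

We have $\|U_h-M_\ell U_h\|_{L^2L^s}\le C\ell^\vartheta$, and $\bar u_h-U_h\to0$ in $L^2L^s$. Moving the mollifier from one factor to the other gives

$$\rho_hU_h\rightharpoonup\rho u,\qquad m_h\rightharpoonup\rho u,\qquad \beta_hU_h\rightharpoonup\beta u,\qquad m_h\otimes U_h\rightharpoonup\rho u\otimes u\qquad\text{in }L^r(Q). \tag{4.2}$$

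Call a sequence $c_h$ *$x$-compact* if it is bounded in $L^r((0,T)\times\mathbb T)$ and
$$\lim_{\ell\to0}\limsup_{h\to0}\|c_h-M_\ell c_h\|_{L^1}=0 .$$
In the same way, (4.1) gives, for every truncation and every $x$-compact $c_h$,

$$(\beta_h-\beta)c_h\rightharpoonup0,\qquad \beta_h-\beta\to0\ \text{ in }L^\nu W^{-1,\nu}\quad(1<\nu<\infty). \tag{4.3}$$

## 5. Pressure integrability and effective flux identities

On $\mathbb T$, let $\mathcal K$ be one of the operators

$$\mathcal K=\Delta^{-1}\operatorname{div}\qquad\text{or}\qquad\mathcal K=M_\ell\operatorname{div}\mathcal L^{-1}.$$

The inverses vanish on constants, and $\ell\in(0,1)$ may depend on $h$. Put $S=\mathcal K\nabla$.

By (1.2), the symbol $A(\xi)$ of $-\mathcal L$ is symmetric and satisfies $A(\xi)\ge c|\xi|^2$. In the first case $S$ is the identity minus the mean. In the second case its symbol is $\widehat M(\ell\xi)\,\xi\cdot A(\xi)^{-1}\xi$. In both cases $S$ is self-adjoint and nonnegative.

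The operators $\mathcal K$ are Fourier multipliers of order $-1$, with symbol bounds uniform in $\ell$. We use two standard facts [25], for $1<\nu<\infty$.

- $\mathcal K$ maps $L^\nu$ to $W^{1,\nu}$. By Sobolev embedding, it also maps $L^1$ to $W^{1/2,r}$ for $r$ close to $1$.
- For smooth $V$, the commutator $[V,\partial_j\mathcal K]$ maps $L^\nu$ to $W^{1,\nu}$ and $W^{-1,\nu}$ to $L^\nu$. Its norm is controlled by finitely many derivatives of $V$.

Fix $\eta\in C_c^\infty(\Omega)$ with $0\le\eta\le1$, and define
$$\Phi_h=\mathcal K(\eta m_h),\qquad \pi_h=\mathcal K\operatorname{div}(\eta\Sigma_h).$$
Then $\Phi_h$ is bounded in $L^\infty W^{1,q}$, and $\pi_h$ is bounded in $L^2L^2$ uniformly in $\eta$.

For any function $\Theta$, write $\dot\Theta=\partial_\tau\Theta+U_h\cdot\nabla\Theta$. Multiply (3.6) by $\eta$ and apply $\mathcal K$. This gives

$$\dot\Phi_h=-S(\eta p_h)+\pi_h+c_h, \tag{5.1}$$

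where
$$c_h=\sum_j[U_{h,j},\partial_j\mathcal K](\eta m_h)+\mathcal K\operatorname{div}(\eta R_h)+\mathcal K\big(\eta f_h+(m_h\otimes U_h+p_h\mathrm{Id}-\Sigma_h-R_h)\nabla\eta\big).$$

The sequence $c_h$ is $x$-compact. Indeed, its second term tends to $0$ in $L^r$, and its third term is bounded in $L^rW^{1/2,r}$. In the first term, split $U_h=M_\epsilon U_h+(U_h-M_\epsilon U_h)$. For fixed $\epsilon$, the smooth part contributes a sequence bounded in $L^2W^{1,q}$. The remainder contributes $O(\epsilon^\vartheta)$ in $L^r$.

**A product rule.** Let $\beta_h=b(\rho_h)$ and $\omega_h=(\rho b'-b)(\rho_h)e_h+\mathcal N_b$. For $\Theta\in L^\infty W^{1,q}$ and the smooth functions $G$ used below, put
$$G^\sharp=\int_0^1G'\big(\check\Theta+y(\Theta-\check\Theta)\big)\,dy .$$
Then $\partial_\tau(\beta_hG(\Theta))=\beta_hG^\sharp\partial_\tau\Theta+G(\check\Theta)\partial_\tau\beta_h$.

Multiply this by $\chi\in C_c^\infty(Q)$, insert (3.2), and integrate by parts. For small $h$ and $\tau$ we obtain

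$$\begin{aligned}\iint\chi\beta_hG^\sharp\dot\Theta={}&\iint\chi\Big(G^\sharp\beta_hU_h\cdot\nabla\Theta-G'(\check\Theta)J[\beta_h]\cdot\nabla\check\Theta\Big)\\&+\iint\Big(G(\check\Theta)\big(\chi\omega_h-J[\beta_h]\cdot\nabla\chi\big)-G(\Theta)\beta_h\,\partial_\tau\chi(t+\tau)\Big).\end{aligned} \tag{5.2}$$

**Lemma 6.** *The sequence $p_h$ is bounded in $L^r_{\rm loc}(Q)$ for some $r>1$.*

*Proof.* Take $\mathcal K=\Delta^{-1}\operatorname{div}$, $\chi\ge0$, and $\eta=1$ on $\operatorname{supp}\chi$. By (5.1), $\dot\Phi_h+p_h$ is bounded in $L^r(\operatorname{supp}\chi)$.

Let $\Lambda=1+|\Phi_h|+|\check\Phi_h|$. Since $q>2d/(d+2)$, this function is bounded in $L^\infty L^\nu$ for some $\nu>2$. We use (5.2) twice, with $\Theta=\Phi_h$ and a small $\theta>0$.

First take $b=1$, $G(0)=0$ and $G'(y)=(1+y^2)^{\theta/2}$. Then $G^\sharp$ is comparable to $\Lambda^\theta$, and $\omega_h=-e_h$. For small $\theta$, the function $\Lambda^\theta$ is bounded in $L^{r'}$ and $\Lambda^{1+\theta}$ is bounded in $L^2$. So the right side of (5.2) is bounded, and
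$$\iint\chi\,p_h\Lambda^\theta\le C .$$

Next take $b=(1+p)^\theta$ and $G=\arctan$. Then $\Lambda^{-2}\le G^\sharp\le1$, and $\beta_h$ is bounded in $L^\infty L^{1/\theta}$. Since $|b''|\le CH''$ and $|\rho b'|\le Cb$, the sequence $\omega_h$ is bounded in $L^1$. As $G$ is bounded, (3.5) shows for small $\theta$ that the right side of (5.2) is bounded. Hence
$$\iint\chi\,p_h^{1+\theta}\Lambda^{-2}\le C .$$

Young's inequality gives $p^{1+\theta^2/(2+\theta)}\le p\Lambda^\theta+p^{1+\theta}\Lambda^{-2}$, which proves the lemma. $\square$

**Lemma 7.** *For every truncation and either choice of $\mathcal K$,*
$$(\beta_h-\beta)\big(S(\eta p_h)-\pi_h\big)\to0\quad\text{in }\mathcal D'(Q).$$

*Proof.* It suffices to prove this along a subsequence of any given subsequence. By (4.1) and the $W^{1,q}$ bound, we may assume that $\Phi_h\to\Phi$ in $L^1$.

By (5.1) and Lemma 6, $\dot\Phi_h$ and $\partial_\tau\Phi_h$ are bounded in $L^r_{\rm loc}(Q)$. Thus $\partial_t\Phi\in L^r_{\rm loc}$, and $\partial_\tau\Phi\to\partial_t\Phi$ in $L^r_{\rm loc}$.

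Apply (5.2) with $\Theta_h=\Phi_h-\Phi$ and $G(y)=\epsilon\arctan(y/\epsilon)$. For fixed $\epsilon$, Lemma 5(a) and the convergence $\Theta_h\to0$ give, in measure on $\operatorname{supp}\chi$,
$$G^\sharp\to1,\qquad G'(\check\Theta_h)\to1,\qquad J[\beta_h]-\beta_hU_h\to0,\qquad \nabla\Theta_h-\nabla\check\Theta_h\to0 .$$
For the last limit we use that $m_h-\check m_h\to0$ in $L^r$, and that time translations of $\nabla\Phi$ converge.

So the first integrand on the right of (5.2) tends to $0$ in measure. It is bounded in $L^r$, and hence its integral tends to $0$. The second integral is at most $C\epsilon$ in modulus, because $|G|\le2\epsilon$ and $\omega_h$ is bounded in $L^1$. On the left, $G^\sharp$ may be replaced by $1$, since $\dot\Theta_h$ is bounded in $L^r_{\rm loc}$.

As $\epsilon$ is arbitrary, $\beta_h\dot\Theta_h\to0$ in $\mathcal D'(Q)$. By (4.2), $\beta_hU_h\rightharpoonup\beta u$ in $L^2L^s$. Therefore
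$$\beta_h\dot\Phi_h=\beta_h\dot\Theta_h+\beta_h\partial_\tau\Phi+\beta_hU_h\cdot\nabla\Phi\ \rightharpoonup\ \beta(\partial_t\Phi+u\cdot\nabla\Phi).$$

The same argument with $b=1$ gives $\dot\Phi_h\rightharpoonup\partial_t\Phi+u\cdot\nabla\Phi$ in $L^r_{\rm loc}$. Hence $(\beta_h-\beta)\dot\Phi_h\rightharpoonup0$. The claim follows from (5.1) and (4.3). $\square$

## 6. Pressure and dilatation are nonnegatively correlated

**Lemma 8.** *We have $\sigma(p_h)\in L^2(Q)$. Moreover,*
$$\epsilon_k:=\|\sigma(p_h-T_k(p_h))\|_{L^2(Q)}\to0\qquad\text{as }k\to\infty .$$

*Proof.* Use Lemma 7 with $\mathcal K=\Delta^{-1}\operatorname{div}$ and $\beta_h=T_k(p_h)$. The spatial mean of $\eta p_h$ is $x$-compact. So where $\eta=1$,
$$\sigma(\beta_h)^2\le\operatorname{Cov}(\beta_h,p_h)=\operatorname{Cov}(\beta_h,\pi_h)\le\sigma(\beta_h)\,\sigma(\pi_h).$$
The first inequality holds because $T_k$ is nondecreasing and $1$-Lipschitz.

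Hence $\iint_{\{\eta=1\}}\sigma(T_k(p_h))^2\le C$, uniformly in $k$ and $\eta$. Fatou's lemma, applied to the formula $\sigma^2=\frac12\mathbb E|X'-X''|^2$, gives $\sigma(p_h)\in L^2(Q)$.

The functions $y-T_k(y)$ are $1$-Lipschitz and tend to $0$ pointwise. Dominated convergence in the same formula gives $\epsilon_k\to0$. $\square$

We use Lemma 8 in the following form. Let $Y_h\rightharpoonup0$ be bounded in every $L^\nu(Q)$, $\nu<\infty$, and let $\chi\in C_c^\infty(Q)$ with $|\chi|\le1$. Then

$$\limsup_{h\to0}\Big|\iint\chi\,(p_h-T_k(p_h))\,Y_h\Big|\le\epsilon_k\limsup_{h\to0}\|Y_h\|_{L^2(Q)} . \tag{6.1}$$

Indeed, the integrand is equi-integrable by Lemma 6. Along subsequences the integral therefore tends to $\iint\chi\operatorname{Cov}(p_h-T_k(p_h),Y_h)$, and the Cauchy–Schwarz inequality applies.

**Proposition 9.** *The function $\Gamma=\operatorname{Cov}(p_h,e_h)\in L^1(Q)$ is nonnegative almost everywhere.*

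*Proof.* Fix $\chi\in C_c^\infty(Q)$ with $0\le\chi\le1$. Choose $\eta=1$ near the spatial projection of $\operatorname{supp}\chi$. Fix $k\ge1$ and $\epsilon\in(0,1)$, and let $\beta_h=T_k(p_h)$. We show that

$$\iint\chi^2\operatorname{Cov}(\beta_h,e_h)=\lim_{h\to0}\iint\chi^2(\beta_h-\beta)e_h\ge-C\epsilon_k-Ck\epsilon. \tag{6.2}$$

In this proof, $C$ may depend on $\chi$ and $\eta$. It does not depend on $k$, $\epsilon$, or the parameters $N$ and $\lambda$ chosen below.

Since $|\Gamma-\operatorname{Cov}(\beta_h,e_h)|\le\sigma(p_h-\beta_h)\sigma(e_h)$, the proposition follows from (6.2) by letting $\epsilon\to0$ and then $k\to\infty$.

**Step 1: separating the scales.** By Plancherel's theorem,
$$\sum_{j\ge0}(2^jh)^2\|\nabla^2M_{2^jh}(\eta U_h)\|_{L^2L^2}^2\le C\|\nabla(\eta U_h)\|_{L^2L^2}^2\le C .$$
So there is a dyadic number $N\ge1/\epsilon$, bounded above in terms of $\epsilon$, such that

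$$\ell\,\|\nabla^2V_h\|_{L^2L^2}\le\epsilon,\qquad\text{where }\ell=Nh,\quad V_h=M_\ell(\eta U_h). \tag{6.3}$$

Along a subsequence, $N$ is constant. Put
$$z_h=u_h-U_h+\Pi(\eta U_h-V_h)\in X_h .$$
By (F2) and (F4),

$$\|z_h\|_h\le C\|u_h\|_h,\qquad \|[z_h]\|_2\le C\ell\|u_h\|_h. \tag{6.4}$$

Near $\operatorname{supp}\chi$ we have $u_h=\Pi V_h+z_h$, and hence

$$e_h=\overline{\operatorname{div}V_h}+\operatorname{div}_hz_h. \tag{6.5}$$

**Step 2: the resolved part.** Take $\mathcal K=M_\ell\operatorname{div}\mathcal L^{-1}$. By (F5),
$$\|\eta(\operatorname{div}\Sigma_h-\mathcal LU_h)\|_{H^{-2}}\le Ch\|u_h\|_h .$$
The norm of $\mathcal K:H^{-2}\to L^2$ is at most $C/\ell$, and $\mathcal K\mathcal L(\eta U_h)=\operatorname{div}V_h$. Therefore
$$\pi_h=\operatorname{div}V_h+\mathcal K\big(\Sigma_h\nabla\eta-[\mathcal L,\eta]U_h\big)+O(1/N)\qquad\text{in }L^2L^2 .$$
The middle term is bounded in $L^2H^1$, so it is $x$-compact.

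Put $W_h=\chi(\beta_h-\beta)$. Since $\beta_h$ is piecewise constant, $\chi W_h-\overline{\chi W_h}\to0$ in $L^2$. Using (4.3) and Lemma 7, we get
$$\iint\chi W_h\,\overline{\operatorname{div}V_h}=\iint\chi W_h\,S(\eta p_h)+O(k\epsilon)+o(1).$$

By (4.3), $[S,\chi]W_h\to0$ in every $L^\nu$, $\nu<\infty$. Self-adjointness of $S$ and Lemma 6 then show that the last integral equals, up to $o(1)$,
$$\iint\chi p_h\,SW_h=\iint W_h\,SW_h+\iint\chi\beta\,SW_h+\iint\chi(p_h-\beta_h)\,SW_h .$$

The first term is nonnegative. The second tends to $0$, because $SW_h\rightharpoonup0$. For the third we use (6.1), together with
$$\limsup_{h\to0}\|SW_h\|_{L^2L^2}\le C\|\sigma(\beta_h)\|_{L^2(Q)}\le C\|\sigma(p_h)\|_{L^2(Q)} .$$
This proves

$$\liminf_{h\to0}\iint\chi^2(\beta_h-\beta)\,\overline{\operatorname{div}V_h}\ge-C\epsilon_k-Ck\epsilon. \tag{6.6}$$

**Step 3: truncating the grid-scale part.** By (6.4),
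$$\sum_{j\ge0}4^j\big|\{(t,x):[z_h]>2^jh\}\big|\le CN^2 .$$
So there is a dyadic number $\lambda\ge1$, bounded above in terms of $\epsilon$, such that the set $B_h=\{[z_h]>\lambda h\}\subset Q$ satisfies $\lambda^2|B_h|\le\epsilon^2$. Along a subsequence, $\lambda$ is constant.

Let $y_h$ be obtained from $z_h$ by setting to zero every degree of freedom of modulus larger than $\lambda h$. Then $y_h=z_h$ on the cells outside $B_h$, and $[y_h]\le\min([z_h],\lambda h)$. Write $B_h(t)$ for the time slice of $B_h$. By (F1) and (6.4),

$$\int_0^T\sum_{K\subset B_h(t)}|y_h|_K^2\,dt\le C\epsilon^2,\qquad \int_0^T\|y_h\|_h^2\,dt\le C,\qquad \|\operatorname{div}_h(z_h-y_h)\|_{L^1(Q)}\le C\epsilon. \tag{6.7}$$

The function $Y_h=\operatorname{div}_hy_h$ is bounded by $C\lambda$. It is the divergence of the Raviart–Thomas interpolant of $y_h$, which has size $O(\lambda h)$. Hence $Y_h\rightharpoonup0$.

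**Step 4: testing at the grid scale.** Let $v_h$ be obtained by multiplying each degree of freedom of $y_h$ by the value of $\chi^2$ at the centre of its face. Let $\chi_K$ be the value of $\chi$ at the centre of $K$. Then $[v_h]\le[y_h]$, and $[v_h-\chi_K^2y_h]\le C\lambda h^2$ on $K$. In particular,
$$\operatorname{div}_hv_h=\chi^2Y_h+O(\lambda h)\qquad\text{uniformly}.$$

Test (2.3) with $v_h(t)$ and integrate in time. Since $|v_h|\le C\lambda h$, Lemma 5(b) shows that the inertia and force terms tend to $0$. Thus
$$\iint\chi^2p_hY_h=\int_0^TA_h(\Pi V_h,v_h)\,dt+\int_0^T\sum_K\chi_K^2A_K(z_h,y_h)\,dt+o(1).$$

By (F5), (F1) and (F2), $|A_h(\Pi V_h,v_h)|\le C\|[v_h]\|_2\|\nabla^2V_h\|_2$. So the first integral is at most $C\epsilon$ in modulus, by (6.3) and (6.4).

In the second integral, the cells outside $B_h$ contribute $\chi_K^2A_K(z_h,z_h)\ge0$. The cells in $B_h$ contribute at least $-C\epsilon$, by (6.7). Hence
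$$\liminf_{h\to0}\iint\chi^2p_hY_h\ge-C\epsilon .$$

Now use (6.1), the convergence $Y_h\rightharpoonup0$, and (6.7). We obtain
$$\liminf_{h\to0}\iint\chi^2(\beta_h-\beta)\operatorname{div}_hz_h\ge-C\epsilon_k-Ck\epsilon .$$
Together with (6.5) and (6.6), this proves (6.2). $\square$

## 7. Strong convergence of the density

We work on $(-1,T)\times\mathbb T$. For $t\le0$, set $\rho_h=\rho_h^0$, and set $u_h$, $J$ and $\mathcal N_b$ equal to zero. Then (3.2) still holds for truncations. For $t<0$ we have $\rho=\rho_0$ and $P=p(\rho_0)$.

Write $D_uX=\partial_tX+\operatorname{div}(Xu)-X\operatorname{div}u$. By Lemma 5(a) and (4.2), we can pass to the limit in (3.2):

$$D_u\,\mathbb Eb(\rho_h)=-\mathbb E\big[\rho_hb'(\rho_h)\big]\operatorname{div}u-\operatorname{Cov}\big((\rho b'-b)(\rho_h),e_h\big)-\mu_b. \tag{7.1}$$

Here the finite measure $\mu_b$ is the weak-$*$ limit of $\mathcal N_b$. We use a diagonal subsequence, and let $k\to\infty$ through powers of $2$.

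**The pressure truncation.** Take $b=T_k\circ p$. Then $\rho b'-b$ is the function $\gamma yT_k'(y)-T_k(y)$ evaluated at $y=p$. These functions are uniformly Lipschitz and converge pointwise to $(\gamma-1)y$. By Lemma 8 and dominated convergence, the covariance in (7.1) tends to $(\gamma-1)\Gamma$ in $L^1$.

Next, $b''\ge-CH_k''$, where $H_k''=H''\mathbf 1_{\{k\le p<2k\}}$. So $\mu_b\ge-C\mu_{H_k}$. Since $\sum_k\mathcal N_{H_k}\le\mathcal N_H$, the masses of the measures $\mu_{H_k}$ are summable and tend to $0$.

Put $X_1^k=\mathbb ET_k(p_h)$ and $B_1^k=\mathbb E[p_hT_k'(p_h)]$. By Proposition 9,

$$D_uX_1^k\le-\gamma B_1^k\operatorname{div}u+\mu_1^k, \tag{7.2}$$

where $\mu_1^k\to0$ in total variation.

**The density truncation.** Take $b=T_k$. Then $|b''|\le Ck^{1-\gamma}H''$, so $\mu_b\to0$ in total variation. As a function of $p$, the expression $\rho b'-b$ has Lipschitz constant at most $Ck^{1-\gamma}$. By Lemma 8, the covariance in (7.1) tends to $0$ in $L^1$.

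Put $X_2^k=\mathbb ET_k(\rho_h)$ and $B_2^k=\mathbb E[\rho_hT_k'(\rho_h)]$. Then

$$D_uX_2^k=-B_2^k\operatorname{div}u+\mu_2^k, \tag{7.3}$$

where $\mu_2^k\to0$ in total variation.

By concavity, $0\le B_i^k\le X_i^k$. Both $(X_1^k,X_2^k)$ and $(B_1^k,B_2^k)$ converge almost everywhere to $(P,\rho)$.

**Renormalization.** Let $\Xi\in C^1([0,\infty)^2)$ be bounded, with $\partial_1\Xi\ge0$ and with $(1+X_i)|\partial_i\Xi(X)|$ bounded for $i=1,2$.

The DiPerna–Lions commutator lemma [8] states that $D_uM_\ell X-M_\ell D_uX\to0$ in $L^1$ as $\ell\to0$, for bounded $X$ and $u\in L^2H^1$. Mollify (7.2) and (7.3) in space and then in time, and apply the chain rule. Remove the time mollifier first and the space mollifier second. This gives
$$D_u\Xi(X^k)\le-\big(\gamma B_1^k\,\partial_1\Xi(X^k)+B_2^k\,\partial_2\Xi(X^k)\big)\operatorname{div}u+C\big(|\mu_1^k|+|\mu_2^k|\big).$$

Letting $k\to\infty$, dominated convergence yields

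$$D_u\Xi(P,\rho)\le-\big(\gamma P\,\partial_1\Xi+\rho\,\partial_2\Xi\big)\operatorname{div}u\qquad\text{in }\mathcal D'((-1,T)\times\mathbb T). \tag{7.4}$$

The choices $\Xi=\pm b(\rho)$ show that $\rho$ satisfies the renormalized continuity equation, including its initial condition.

**The defect vanishes.** Let $Y=(P/a)^{1/\gamma}-\rho$. By Jensen's inequality $Y\ge0$, and $Y=0$ for $t<0$.

Let $\rho',\rho''$ be independent samples of the Young measure. By the inequalities of Minkowski and Jensen,
$$Y^\gamma\le\mathbb E|\rho'-\rho|^\gamma\le\mathbb E|\rho'-\rho''|^\gamma\le a^{-1}\,\mathbb E|p(\rho')-p(\rho'')|\le C\sigma(p_h).$$
So $Y\in L^2$ by Lemma 8, although $\rho$ itself need not be square integrable.

Let $\zeta$ be smooth, with $0\le\zeta\le1$, $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. The function
$$\Xi(P,\rho)=\zeta(\rho/R)\,T_R\big((P/a+\epsilon)^{1/\gamma}-\rho\big)$$
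is admissible in (7.4). Let $\epsilon\to0$ by dominated convergence. With $\Xi_R=\zeta(\rho/R)T_R(Y)$, we get
$$\partial_t\Xi_R+\operatorname{div}(\Xi_Ru)\le\Big[\zeta(\rho/R)\big(T_R(Y)-YT_R'(Y)\big)-\frac\rho R\zeta'(\rho/R)\,T_R(Y)\Big]\operatorname{div}u .$$

The bracket is bounded by $CY$, and it vanishes where $\rho\le R$ and $Y\le R$. Integrating over $\mathbb T$ gives, for almost every $t$,
$$\int\Xi_R(t)\,dx\le C\iint_{\{\max(\rho,Y)>R\}}Y\,|\operatorname{div}u| .$$

The right side tends to $0$ as $R\to\infty$. By Fatou's lemma, $Y=0$ almost everywhere. This means that $\mathbb Ep(\rho_h)=p(\mathbb E\rho_h)$.

Since $p$ is strictly convex, the Young measure of $\rho_h$ is a Dirac mass. Hence $\rho_h\to\rho$ in measure. By Lemmas 4 and 6,

$$\rho_h\to\rho\ \text{ in }L^2L^{s'}\text{ and in }L^\gamma_{\rm loc}(Q),\qquad p_h\to p(\rho)\ \text{ in }L^1_{\rm loc}(Q). \tag{7.5}$$

## 8. End of the proof of Theorem 1

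**Gravity.** Suppose that $\int_0^T\|v_h\|_h^2\,dt\le C$. We claim that

$$\int_0^T\Big|\mathcal G_h(\rho_h;v_h)-\int\rho g\cdot v_h\Big|\,dt\to0. \tag{8.1}$$

For the standard gravity term this follows from (7.5).

For (2.4), use (3.1) and the identity $\sum_{F\subset\partial K}|F|(\psi_F-\bar\psi_K)n=\int_K\nabla\psi$. They give
$$\Big|\mathcal G_h(\rho_h;v)-\int\rho_hg\cdot v\Big|\le C\Big(\big\|\max_L|\rho_L-\rho_K|\big\|_{s'}\|v\|_s+h\|\rho_h\|_{s'}\|\nabla_hv\|_s\Big).$$
The jumps of $\rho_h$ tend to $0$ in $L^2L^{s'}$, by (7.5) and approximation of $\rho$ by smooth functions. With (F2), this proves (8.1).

**The equations.** The continuity equation follows from (2.2), Lemma 5(a) and (4.2). Its renormalized form was obtained from (7.4).

Test (3.6) with $\phi\in C_c^\infty([0,T)\times\Omega)$. The terms converge as follows.

- The inertial terms converge by (4.2) and the convergence of $m_h^0$.
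- The viscous term converges by (F5).
- The force converges by (F4) and (8.1) with $v_h=\Pi\phi$.
- The pressure converges by (7.5). Its $L^\infty L^1$ bound controls the contribution near $t=0$.

This gives the momentum equation with datum $m_0$.

**Kinetic energy.** By (7.5), $\sqrt{\rho_h}\,\bar u_h\rightharpoonup\sqrt\rho\,u$ in $L^2(Q)$. By (4.2) and (F2),
$$\iint\rho_h|\bar u_h|^2=\iint m_h\cdot\bar u_h\to\iint\rho|u|^2 .$$
So the convergence is strong.

**Energy inequality.** By (3.4) and (2.3), for every $t$,
$$\mathcal E(\rho_h,m_h)(t)+\int_0^tA_h(u_h,u_h)\le\mathcal E(\rho_h^0,m_h^0)+\int_0^t\!\!\int f_h\cdot u_h+O(\sqrt\tau).$$

The force term converges by (8.1). Along a subsequence, Fatou's lemma handles the energy for almost every $t$.

For $\phi\in C_c^\infty(Q)$ we have $A_h(u_h,u_h)\ge2A_h(u_h,\Pi\phi)-A_h(\Pi\phi,\Pi\phi)$. Apply (F5), and then let $\phi\to u$ in $L^2H^1_0$. This gives
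$$\liminf_{h\to0}\int_0^tA_h(u_h,u_h)\ge\int_0^t\!\!\int\mathbb A\nabla u:\nabla u .$$

The energy inequality follows, and Theorem 1 is proved. $\square$
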